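\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\fe}{{\mathfrak e}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow up rates for charge one wave maps]{Classification of the blow up rates for charge one equivariant critical wave maps}
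\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35L71, 35B44, 58J45}
\keywords{Wave maps, bubbling, blow-up rates, Morawetz estimates}

\begin{abstract}
We determine all rates $\lambda(t)$ at which a finite energy co-rotational wave map $\R^{2+1}\to S^2$ can concentrate a single harmonic map $Q(\lambda(t)r)$ as $t\to0$. A function with $t\lambda(t)\to\infty$ occurs if and only if $1/\lambda$ is asymptotic to a function $\mu$ for which both $\mu'\log|\mu'|$ and the primitive of $\mu'^2/\mu$ belong to $H^{1/2}$ near $t=0$. No regularity, monotonicity or growth condition is imposed on $\lambda$. The power laws of Krieger, Schlag and Tataru are a special case.
\end{abstract}

\maketitle

\section{Introduction}

A co-rotational map $\R^{2+1}\to S^2$ has the form $(\sin u\cos\theta,\sin u\sin\theta,\cos u)$, where $(r,\theta)$ are polar coordinates and $u=u(t,r)$. It is a wave map when
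\begin{equation}\label{WM}
-u_{tt}+u_{rr}+\frac{u_r}{r}=\frac{\sin 2u}{2r^2}.
\end{equation}
The conserved energy
\[
\cE(u)=\frac12\int_0^\infty\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr
\]
is scale invariant, and $Q(r)=2\arctan r$ is a static solution with $\cE(Q)=2$. By a finite energy solution we mean one given by the local theory in the energy space \cite{STZ}, \cite{SS}. On compact time intervals such a solution is a limit of smooth ones. It can only break down by concentrating energy at $r=0$. We place the singularity at $t=0$ and approach it from $t>0$.

\begin{defi}
A function $\lambda:(0,t_0]\to(0,\infty)$ with $t\lambda(t)\to\infty$ as $t\to0$ is a \emph{blow-up rate} if \eqref{WM} has a finite energy solution on some interval $(0,T]$ such that
\begin{equation}\label{bubble}
u=Q(\lambda(t)r)+\eps,\qquad \lim_{t\to0}\int_0^t\Big(u_t^2+\eps_r^2+\frac{\eps^2}{r^2}\Big)r\,dr=0.
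\end{equation}
\end{defi}

Struwe \cite{Str} showed that singularities form by the bubbling of harmonic maps, faster than the self-similar rate. By soliton resolution \cite{DKMM}, \cite{JL}, every singularity with one bubble has the form \eqref{bubble}, up to the symmetries $u\mapsto j\pi\pm u$. This includes all singularities of degree one solutions with energy below $3\cE(Q)$, see \cite{CKLS}.

The first examples are due to Krieger, Schlag and Tataru \cite{KST}, who proved that $t^{-1-\nu}$ is a blow-up rate for every $\nu>\frac12$. Gao and Krieger \cite{GK} extended this to $\nu>0$. Rapha\"el and Rodnianski \cite{RR} found a stable regime with $\lambda\asymp t^{-1}e^{\sqrt{|\log t|}}$, whose constant was determined by Kim \cite{Kim}. Jeong \cite{Jeo} obtained a sequence of further rates from smooth data. Rodriguez \cite{Rod} constructed blow-up at the threshold energy in degree zero. Jendrej, Lawrie and Rodriguez \cite{JLR} prescribed a radiation which vanishes like $r^\nu$, $\nu>\frac92$, and showed that it forces $\lambda\asymp t^{-1-\nu}|\log t|$. Recently Colbrook \cite{Col} constructed wave maps into a large class of targets which concentrate at the rate $e^{1/t}$. Oscillating rates appear in \cite{DHKS} for the quintic wave equation, and in Pillai's work \cite{Pil} on \eqref{WM} in infinite time. Each of these papers treats a particular family of rates. Here we describe the set of all of them.

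\begin{theorem}\label{Main}
Let $\lambda:(0,t_0]\to(0,\infty)$ be any function with $t\lambda(t)\to\infty$ as $t\to0$. Then $\lambda$ is a blow-up rate if and only if there are $T>0$ and a positive function $\mu\in C^1((0,T])$ such that $\lambda(t)\mu(t)\to1$ as $t\to0$ and
\begin{equation}\label{cond}
\mu'\log|\mu'|\in H^{\frac12}(0,T),\qquad \int_t^T\frac{\mu'(s)^2}{\mu(s)}\,ds\in H^{\frac12}(0,T).
\end{equation}
In that case the solution in \eqref{bubble} can be chosen smooth in the cone $r<t$, of degree one, and with energy arbitrarily close to $\cE(Q)$.
\end{theorem}

Here $0\log0=0$. The following consequences show how large the class is, and that neither condition in \eqref{cond} reduces to a growth condition.

\begin{cor}\label{Cor}
a) If $\lambda\to\infty$ and $\lambda^{-1/2}\in W^{1,2+\alpha}(0,t_0)$ for some $\alpha>0$, then $\lambda$ is a blow-up rate. This covers all powers $t^{-1-\nu}$ with $\nu>0$, rates of arbitrarily fast growth, and rates which oscillate between these.

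b) Every continuous blow-up rate satisfies $\int_0 t^{-3}\lambda^{-2}\,dt<\infty$.

c) The function $\lambda_\alpha=t^{-1}|\log t|^{1/2}(\log|\log t|)^\alpha$ is a blow-up rate if and only if $\alpha>\frac12$. The monotone function $\lambda_\alpha/(2+\sin\log t)$ is one if and only if $\alpha>\frac32$.

d) There is a smooth monotone $\lambda$ with $e^{1/t}\le\lambda\le2e^{1/t}$ which is not a blow-up rate, although both bounds are.
\end{cor}

Theorem~\ref{Main} concerns the energy class. We do not claim extra regularity across the light cone, such as the $H^{1+\nu-}$ regularity which \cite{KST} provides for power laws. Nor do we treat several concentric bubbles; for co-rotation index two see \cite{JK}, \cite{KP}.

The following heuristic explains \eqref{cond}. On a time interval of length $h$, the size $\ell=1/\lambda$ of the soliton should obey
\[
\frac{d^2}{dt^2}\Big(\ell\log\frac h\ell\Big)+\frac{\ell'^2}{2\ell}=f.
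\]
The force $f$ is essentially the trace on the axis of a finite energy wave in $\R^{4+1}$, so it lies in $H^{-1/2}$. The theorem says that the two terms on the left must lie in $H^{-1/2}$ separately, and that there is no other obstruction.

The proof has two parts. For sufficiency, we first regularize the scale (Section~\ref{sec:scales}). We then build an approximate solution from a logarithmic correction, modelled on the first correction in \cite{KST}, and one free wave. It is completed to an exact solution by evolving in $r$ from the axis, using the classical Riemann function of the Euler--Poisson--Darboux equation (Sections~\ref{sec:app}, \ref{sec:pert}). No spectral theory is needed.

For necessity, the difficulty is that a small amount of high frequency radiation can exert a large mean force on the soliton. We show that this force has a sign at all frequencies, so that $\ell\log(h/\ell)$ is almost concave (Sections~\ref{sec:mod}, \ref{sec:cubic}). A positive concave function cannot oscillate. Hence each oscillation of $\ell$ requires radiation which exceeds the tail of the soliton by a logarithm, and this gain closes a Morawetz estimate up to the blow-up time (Sections~\ref{sec:inner}, \ref{sec:final}).

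Several tools come from earlier work. The Bogomol'nyi factorization is central in \cite{RS}, \cite{RR}. Modulation parameters of the type $\ell\log(h/\ell)$ are used in \cite{Rod}, \cite{JLR}. The radial multiplier is that of Morawetz \cite{Mor}, and Lemma~\ref{lem:cone} is a quantitative version of the argument in null coordinates from \cite{CTZ}, see also \cite{SS}.

\smallskip
\noindent{\bf Notation.} We write $Q_\ell=Q(r/\ell)$ and $\|g\|_H^2=\int_0^\infty(g_r^2+r^{-2}g^2)r\,dr$, so that $\|g\|_\infty\le\|g\|_H$. We set
\[
I(t,h)=[t-h,t+h],\qquad f[t,h]=\int_{I(t,h)}f(s)\,ds,
\]
and $\sT(t,h)=\{(s,x):0\le x\le h-|s-t|\}$. Integrals over plane regions are taken with respect to Lebesgue measure. The cutoff $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Only small times matter, and we decrease $T$ without comment.

\section{Admissible scales}\label{sec:scales}

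Let $[F]_J^2=\iint_{J\times J}|F(t)-F(s)|^2|t-s|^{-2}$. We write $F\in H^{1/2}$ if $[F]_{(0,T)}<\infty$ for some $T$. Let
\[
\Sigma=\{(t,h):0<h<t/100,\ t<T\}.
\]
By the trace theorem for this triangle, $F\in H^{1/2}$ whenever $F$ is the value at $h=0$ of a function with gradient in $L^2(\Sigma)$. For locally bounded $f\ge0$ we write $f\in H^{-1/2}$ if its primitive $F$ is in $H^{1/2}$. We have
\begin{equation}\label{Hminus}
[F]^2_{(0,T)}=\iint_{I(t,h)\subset(0,T)}\frac{f[t,h]^2}{h^2},
\end{equation}
and the mollification of $F$ at scale $h$ has gradient $O(f[t,h]/h)$. Hence $f\in H^{-1/2}$ if and only if $\iint_\Sigma f[t,h]^2h^{-2}<\infty$.

A \emph{scale} is a positive function $\ell\in C^1((0,T])$ with $\ell(t)=o(t)$. To it we attach
\[
m=\frac{\ell'^2}{\ell},\qquad b(t,h)=\frac1h\max_{I(t,h)}\ell,\qquad
\beta(t,h)=\frac1h\inf_{P\text{ affine}}\ \max_{I(t,h)}\Big|\ell\log\frac h\ell-P\Big|.
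\]
Let $\kappa_0$ be a small absolute constant. For $0<\kappa\le\kappa_0$, let $h_\kappa(t)$ be the largest $h\le\kappa^2t$ with $\osc_{I(t,h)}\log\ell\le\kappa$. This function is positive and $1$-Lipschitz. Put
\[
d_\kappa=\kappa h_\kappa,\qquad V_\kappa=\ell/d_\kappa^2,\qquad \Omega_\kappa=\Sigma\cap\{h>d_\kappa(t)\}.
\]

\begin{defi}
The scale $\ell$ is \emph{admissible} if for every $\kappa\in(0,\kappa_0]$
\[
\iint_{\Omega_\kappa}\frac{m[t,h]^2+\beta(t,h)^2}{h^2}<\infty.
\]
\end{defi}

\begin{lemma}\label{lem:V}
a) For $d_\kappa(t)\le h\le t/10$,
\[
b(t,h)\lesssim V_\kappa[t,h]\lesssim_\kappa m[t,2h+h_\kappa(t)]+\int_{I(t,h)}\frac{\ell(s)}{s^2}\,ds.
\]
b) If $\iint_{\Omega_\kappa}m[t,h]^2h^{-2}<\infty$, then $\int_0\ell^2t^{-3}dt<\infty$ and $V_\kappa\in H^{-1/2}$.

\noindent c) A scale which satisfies \eqref{cond} is admissible.
\end{lemma}

\begin{proof}
a) Let $s\in I(t,h)$. Then $d_\kappa(s)\le2h$, and $V_\kappa\asymp V_\kappa(s)$ on $I(s,d_\kappa(s))$. So $V_\kappa[t,h]\gtrsim\ell(s)/d_\kappa(s)\gtrsim\ell(s)/h$.

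If $h_\kappa(s)=\kappa^2s$, then $V_\kappa(s)\lesssim_\kappa\ell(s)/s^2$. Otherwise $\log\ell$ oscillates by $\kappa$ on $I(s,h_\kappa(s))\subset I(t,2h+h_\kappa(t))$, whence $\kappa\sqrt{\ell(s)}\lesssim\int_{I(s,h_\kappa(s))}\sqrt m$. Thus $\sqrt{V_\kappa(s)}$ is at most $C_\kappa$ times the maximal function of $\sqrt m\,1_{I(t,2h+h_\kappa(t))}$. The maximal theorem in $L^2$ gives the upper bound.

b) The region $t/200<h<t/100$ shows that the numbers $m_j=\int_{2^{-j-1}}^{2^{-j}}m$ are square summable. Since $\ell(0+)=0$, Cauchy--Schwarz gives
\[
\Big(2^j\max_{t\le2^{-j}}\ell\Big)^{1/2}\le\sum_{i\ge j}2^{(j-i)/2}m_i^{1/2}.
\]
By Young's inequality the fourth powers of the left side are summable, so $\int_0\ell^2t^{-3}<\infty$. Now a) gives $\iint_{\Omega_\kappa}V_\kappa[t,h]^2h^{-2}<\infty$. Here we use $2h+h_\kappa\le3h/\kappa$ when $h\le t/400$, the numbers $m_j$ when $h>t/400$, and Cauchy--Schwarz for the last term in a). For $h\le d_\kappa(t)$ we use $V_\kappa[t,h]\lesssim(h/d_\kappa)V_\kappa[t,d_\kappa]$.

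c) Let $F=\ell'\log|\ell'|$ and $y=h\ell'/\ell$. Then
\[
\Big(\ell\log\frac h\ell\Big)'+F=\frac\ell h\,(y\log|y|-y)=O\Big(\frac\ell h+hm\Big).
\]
Therefore
\[
\beta(t,h)^2\lesssim b(t,h)^2+m[t,h]^2+h^{-2}\iint_{I(t,h)^2}|F(s)-F(s')|^2.
\]
Integrate against $h^{-2}$ over $\Omega_\kappa$. The last term contributes $O([F]^2)$, and the others are finite by a) and b).
\end{proof}

\begin{proposition}\label{prop:reg}
Let $\ell$ be admissible. There are smooth positive functions $\mu,d$ with $\mu/\ell\to1$ and $\mu/d\to0$ such that
\begin{equation}\label{symb}
d\le\frac t{400},\qquad|d'|\le\frac1{100},\qquad|d^{(j)}|\lesssim_jd^{1-j},\qquad|\mu^{(j)}|\lesssim_j\mu d^{-j},
\end{equation}
and such that $V=\mu/d^2$ and $\zeta=\mu\log(d/\mu)$ satisfy
\begin{equation}\label{reg}
V\in H^{-\frac12},\quad\zeta'\in H^{\frac12},\quad\int_0d\,(V^2+\zeta''^2)\,dt<\infty,\quad[\zeta']_J^2\lesssim\int_JV
\end{equation}
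for all intervals $J\subset(0,T)$. Moreover, $\mu$ satisfies \eqref{cond}.
\end{proposition}

\begin{proof}
{\bf Step 1:} {\em The choice of $d$ and $\mu$.} Let $\kappa_j=2^{-j}\kappa_0$ and $T=T_0>T_1>\dots\to0$. The function
\[
\tilde d(t)=\inf_{j\ge0}\big(d_{\kappa_j}(t)+\kappa_0(t-T_j)_+\big)
\]
is $\kappa_0$-Lipschitz. The terms with $t\ge2T_j$ exceed $d_{\kappa_0}(t)$, so
\[
\min_{j:\,t<2T_j}d_{\kappa_j}(t)\le\tilde d(t)\le\min_{j:\,t\le T_j}d_{\kappa_j}(t).
\]
A Whitney partition of unity gives a smooth $d$ with $\tilde d\le d\le2\tilde d$ which obeys \eqref{symb}. If the $T_j$ decrease fast enough, then Lemma~\ref{lem:V} and summation in $j$ yield
\begin{equation}\label{diag}
\ell/d^2\in H^{-\frac12},\qquad\iint_{\Sigma\cap\{h>d\}}\frac{(\beta+b)^2}{h^2}<\infty.
\end{equation}
Take an even $\phi\in C_0^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$, and put
\[
\mu(t)=\int\ell(t+sd(t))\phi(s)\,ds.
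\]
For $t\le T_j$ the oscillation of $\log\ell$ on $I(t,2d(t))$ is at most $\kappa_j$. Hence $\mu/\ell\to1$, the bounds \eqref{symb} hold, and $V\in H^{-1/2}$. Since $V[t,h]\asymp hV(t)$ for $h\le d(t)$, we obtain $\int_0dV^2<\infty$. As $d$ and $V$ vary by bounded factors on $I(t,d(t))$, this implies $\mu/d=dV\to0$.

\smallskip
{\bf Step 2:} {\em The bounds for $\zeta$.} Let
\[
\Xi(t,h)=\int\Big(\ell\log\frac h\ell\Big)'(t+hs)\,\phi(s)\,ds.
\]
Move the derivative onto $\phi$. The $t$ and $h$ derivatives of the resulting kernel annihilate affine functions, so $|\nabla\Xi|\lesssim(\beta+b)/h$.

Fix $t$ and $h\in[d(t),2d(t)]$, and let $L_0=\log(h/\ell(t))$. On $I(t,h)$ we have $\ell\log(h/\ell)=L_0\ell+O(\ell)$. So for some affine $P$,
\[
|L_0\ell-P|\lesssim h(\beta+b)\ \text{ on }I(t,h),\qquad|\Xi(t,h)-P'|\lesssim\beta.
\]
The averaging which defines $\mu$ reproduces $P$, and the $j$-th derivative of $\zeta-L_0\mu$ at $t$ is $O(\mu d^{-j})$. It follows that
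\[
|\zeta'(t)-\Xi(t,h)|+d(t)|\zeta''(t)|\lesssim(\beta+b)(t,h).
\]
By \eqref{diag}, $\int_0d\,\zeta''^2<\infty$, and $\chi(h/d)\zeta'+(1-\chi(h/d))\Xi$ has gradient in $L^2(\Sigma)$. Thus $\zeta'\in H^{1/2}$.

\smallskip
{\bf Step 3:} {\em Conclusion.} Suppose that $|F|\lesssim F_0$, and that
\[
|F(t)-F(s)|\lesssim F_0(t)\big(|t-s|/d(t)\big)^{3/4}\quad\text{for }|t-s|\le d(t).
\]
Splitting the double integral at $|t-s|=\max(d(t),d(s))$ gives $[F]_J^2\lesssim\int_JF_0^2/d$. With $F=\zeta'$ and $F_0=(\mu/d)\log(d/\mu)$ this proves the last bound in \eqref{reg}. It also applies, with $F_0=\mu/d$, to
\[
F=\mu'\log|\mu'|+\zeta'=\frac\mu d\,(y\log|y|-y+d'),\qquad y=\frac{d\mu'}\mu.
\]
Hence $\mu'\log|\mu'|\in H^{1/2}$. Finally $\mu'^2/\mu\lesssim V\in H^{-1/2}$.
\end{proof}

\section{Energy identities}

For a solution of \eqref{WM} we always write
\[
p=u_t,\qquad q=u_r-\frac{\sin u}r,\qquad w=u-\pi,\qquad v=\sqrt r\,w.
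\]
The identities below are checked for smooth solutions. Their integrated forms extend to finite energy solutions by approximation. First,
\begin{equation}\label{pq}
q_t=p_r-\frac{\cos u}rp,\qquad p_t=q_r+\frac{1+\cos u}rq.
\end{equation}
Thus $\partial_t(r(p^2+q^2))=2\partial_r(rpq)$, and $\int_0^t(p^2+q^2)r\,dr$ is nondecreasing in $t$.

\begin{remark}\label{rem:ext}
Let $u$ satisfy \eqref{bubble}, and let it be either a finite energy solution or a smooth solution in the cone $r<t$. At a small time $T$ keep its data on $r<T$, and use $(\pi+\chi(r/T)w(T,T),0)$ on $r>T$. The backward evolution of these data agrees with $u$ in the cone. It therefore does not concentrate at a positive time, and it exists on $(0,T]$. It has degree one, and
\[
\int_0^\infty(p^2+q^2)r\,dr=2\cE-2\cE(Q)
\]
is as small as we wish if $T$ is small.
\end{remark}

Next, $\partial_r(v_t^2+v_r^2-U)-2\partial_t(v_tv_r)=B$, where
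\begin{align*}
U&=r^{-1}(\sin^2w-\tfrac14w^2)=(\tfrac34+O(w^2))\,w^2/r,\\
B&=r^{-2}(\sin^2w+\tfrac12w\sin2w-\tfrac12w^2)=(\tfrac32+O(w^2))\,w^2/r^2.
\end{align*}
For a bounded Lipschitz weight $\alpha$ which vanishes near $r=0$ we obtain the Morawetz identity
\begin{equation}\label{Mor}
\int_{t_1}^{t_2}\!\!\int\big[\alpha B+\alpha_r(v_t^2+v_r^2-U)-2\alpha_tv_tv_r\big]dr\,dt=-2\Big[\int\alpha v_tv_r\,dr\Big]_{t_1}^{t_2}.
\end{equation}

Finally, let $E_\pm=r(u_t\pm u_r)^2+r^{-1}\sin^2u$ and $E=E_++E_-$.

\begin{lemma}\label{lem:cone}
Let $\frac1{20}\le\theta\le\frac12$.

a) A finite energy solution on $(0,T]$ satisfies $\int_0^{T/2}E(t,\theta t)\,dt\lesssim\cE(u)$.

b) A smooth solution in the open cone $r<t$ satisfies
\[
\int_{\theta t}^tE(t,r)\,dr\lesssim\int_0^{2t}E(s,\theta s)\,ds.
\]
\end{lemma}

\begin{proof}
In the coordinates $\xi=t-r$, $\eta=t+r$, the equation gives
\[
|\partial_\xi E_+|+|\partial_\eta E_-|\lesssim r^{-1}\sqrt{E_+E_-}.
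\]
The region $\theta t\le r\le t$ corresponds to $0\le x:=\xi/\eta\le x_0:=\frac{1-\theta}{1+\theta}$, and there $r\asymp\eta$. Let
\[
y(x)=\int_0^{\eta_0}(E_++xE_-)(x\eta,\eta)\,d\eta+\int_{x\eta_0}^{x_0\eta_0}E_-(\xi,\eta_0)\,d\xi.
\]
Write the integral of $xE_-$ as $\int_0^{x\eta_0}E_-(\xi,\xi/x)\,d\xi$ and differentiate. Formally this gives
\[
|y'(x)|\lesssim\int_0^{\eta_0}\sqrt{E_+E_-}(x\eta,\eta)\,d\eta\le x^{-1/2}y(x).
\]
To avoid the vertex we truncate. If $E_\pm$ are multiplied by $1_{\eta>\tau}$, the extra term in $y'$ is negative, so the upper bound for $y'$ holds. If they are multiplied by $1_{\xi>\tau}$, the extra term is positive, so the lower bound holds. Gronwall's inequality and $\tau\to0$ give $y(x_0)\lesssim y(0)$ in case a), and $y(x)\lesssim y(x_0)$ in case b).

In a) take $\eta_0=T$. Then $y(0)$ is a sum of two null fluxes, so it is $O(\cE(u))$. In b) take $\eta_0=2t$. Then
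\[
\iint\eta^{-1}\sqrt{E_+E_-}\,d\xi\,d\eta\le\int_0^{x_0}x^{-1/2}y(x)\,dx\lesssim y(x_0).
\]
The claim follows by integrating $\partial_\xi E_+$ and $\partial_\eta E_-$ along characteristics, from the line $x=x_0$ to the time slice.
\end{proof}

\section{Approximate solutions}\label{sec:app}

Let $\cL=-\partial_t^2+\partial_r^2+r^{-1}\partial_r-r^{-2}$ and $n(w)=\frac12\sin2w-w$. Then \eqref{WM} reads $\cL u=r^{-2}n(u)$, or equivalently $\cL w=r^{-2}n(w)$. Since $n'=-2\sin^2$,
\begin{equation}\label{nlip}
|n(w+g)-n(w)|\lesssim|g|\sin^2w+|g|^3.
\end{equation}

We treat $r$ as the evolution variable. The regular solution of $\cL g=0$ with $g_r(t,0)=f(t)$ is
\[
\cW f(t,r)=\frac{2r}\pi\int_{-1}^1f(t+rx)\sqrt{1-x^2}\,dx.
\]
On the Fourier side in $t$, $\cW$ is multiplication by $2J_1(\omega r)/\omega$. The regular solution of $\cL g=F$ with $g_r(t,0)=0$ is given by Riemann's formula \cite{Cop} for the equation satisfied by $\sqrt r\,g$:
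\[
\cK F(t,r)=\frac12\iint_{\sT(t,r)}\sqrt{\frac xr}\,P_{\frac12}\Big(\frac{r^2+x^2-(t-s)^2}{2rx}\Big)F(s,x)\,ds\,dx.
\]
The argument $z$ of the Legendre function lies in $[1,r/x]$. By Jensen's inequality, $0<P_{1/2}(z)=\frac1\pi\int_0^\pi(z+\sqrt{z^2-1}\cos\theta)^{1/2}d\theta\le\sqrt z$. Hence
\begin{equation}\label{K}
|\cK F(t,r)|\le\frac12\iint_{\sT(t,r)}|F|.
\end{equation}

\begin{lemma}\label{lem:side}
For every $f\in C^\infty(0,T)$, equation \eqref{WM} has a solution in $\sT_0=\{0\le r<\min(t,T-t)\}$ such that $u/r$ is smooth and even in $r$, and $u_r(t,0)=f(t)$.
\end{lemma}

\begin{proof}
We solve $u=\cW f+\cK(r^{-2}n(u))$ on each compact triangle $\sT(t,h)\subset\sT_0$. For small $r$ this is a contraction in the norm $\sup|u|/r$, by \eqref{K} and $|n'(u)|\le2u^2$. Away from $r=0$ it is a Volterra equation with a globally Lipschitz nonlinearity, so the solution extends to the whole triangle. Time derivatives solve linear Volterra equations of the same type. Regularity in $r$ then follows from $(r^3\psi_r)_r=r^3\psi_{tt}+n(r\psi)$, where $\psi=u/r$.
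\end{proof}

Now let $\mu,d,V,\zeta$ be as in Proposition~\ref{prop:reg}. In this section and the next, $D=\mu^2+r^2$ and $L=\log(d/\mu)$. The functions $\mu,d,V,L$ vary by bounded factors on $I(t,10d(t))$. Define
\[
u^a=\pi+\chi(r/d)\,(Q_\mu-\pi+g_0)+W,\qquad g_0=\mu''r\log\frac d{\sqrt D},\qquad W=-\cW\zeta''.
\]

\begin{proposition}\label{prop:app}
On every triangle $\sT(t,h)\subset\sT_0$,
\begin{equation}\label{W}
\sup_{\sT(t,h)}W^2+\iint_{\sT(t,h)}\frac{W^2}{r^2}\lesssim[\zeta']^2_{I(t,h)}.
\end{equation}
If $u^a+e$ solves \eqref{WM}, then
\begin{equation}\label{eeq}
|\cL e|\lesssim S+1_{r\le d}\frac{\mu^2}{D^2}|e|+\frac{|e|^3}{r^2},
\end{equation}
where
\[
S=1_{r\le4d}\,V\Big(\frac{\mu^2r}{D^2}\log\Big(2+\frac r\mu\Big)+\frac1d\Big)+1_{r>4d}\frac{|W|^3}{r^2},\qquad\iint_{\sT(t,h)}S\lesssim V[t,h].
\]
\end{proposition}

\begin{proof}
Extend $\zeta'$ from $I(t,h)$ to $\R$ with comparable seminorm. Then $|\widehat W|=2|J_1(\omega r)\widehat{\zeta'}|$. The bound \eqref{W} follows from $\int J_1(\omega r)^2|\omega|^{-1}d\omega=C$ and $\int J_1(\omega r)^2r^{-2}dr=C|\omega|$. Together with \eqref{reg} it gives the bound for $\iint S$.

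For $r\le4d$, \eqref{symb} gives $W=-r\mu''L+O(Vr+VLr^3d^{-2})$. Since $L=\log(d/\sqrt D)+\log(\sqrt D/\mu)$, we get
\[
|g_0+W|\lesssim Vr\log(2+r/\mu).
\]
In the same region,
\[
|\partial_t^2g_0|+r^{-2}(|g_0|^3+|W|^3)\lesssim V/d,
\]
because $(\mu/d)^2L^3$ is bounded. Direct computation gives
\[
\partial_t^2Q_\mu=-\frac{2\mu''r}D+\frac{4\mu\mu'^2r}{D^2},\qquad(\cL+\partial_t^2)g_0=-\frac{2\mu''r}D-\frac{2\mu''\mu^2r}{D^2}.
\]
For $r\le d$ the equation for $e$ is
\[
\cL e=\partial_t^2Q_\mu-\cL g_0+r^{-2}\big(n(Q_\mu+g_0+W+e)-n(Q_\mu)\big).
\]
The terms $2\mu''r/D$ cancel, and \eqref{eeq} follows from \eqref{nlip} and $\sin Q_\mu=2\mu r/D$. For $d\le r\le2d$, the function $\chi(r/d)(Q_\mu-\pi+g_0)$ is $O(\mu/d)$ and its image under $\cL$ is $O(V/d)$. It vanishes for $r\ge2d$. In both regions \eqref{eeq} follows from $|n(w)|\lesssim|w|^3$.
\end{proof}

\section{The perturbed equation}\label{sec:pert}

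\begin{proposition}\label{prop:exist}
Let $u=u^a+e$ be the solution from Lemma~\ref{lem:side} with $u_r(t,0)=u^a_r(t,0)$. Then \eqref{bubble} holds with $\lambda=1/\mu$.
\end{proposition}

\begin{proof}
{\bf Step 1:} {\em For $r\le4d$ we have $|e|/r+|\nabla_{t,r}e|\lesssim V$.} Work in a triangle $\sT(t,h)$ with $h\le4d(t)$, and freeze $\mu,d,V$ at $t$. Let $y(r)$ be the supremum of $|e(s,x)|/(xV)$ over the part $x\le r$ of the triangle. It is continuous, and $y(0+)=0$. By \eqref{K} and \eqref{eeq},
\[
y(r)\lesssim1+\int_0^r\frac{\mu^2x}{(\mu^2+x^2)^2}\,y(x)\,dx+(dV)^2y(r)^3.
\]
Since $dV\to0$, Gronwall's inequality and continuity give $y\lesssim1$. For the gradient, integrate $(\partial_r^2-\partial_t^2)(\sqrt r\,e)=\sqrt r(\cL e+\frac34r^{-2}e)$ along characteristics from $r=0$. This gives $|\nabla(\sqrt r\,e)|\lesssim V\sqrt r$.

\smallskip
{\bf Step 2:} {\em For $r\le t/2$ we have $|e(t,r)|\lesssim V[t,r]$.} The region $\sT_0\cap\{r\le t/2\}$ contains the triangle below each of its points. By Step~1, the linear term in \eqref{eeq} is $O(S)$. Fix a triangle in this region, and now let $y(r)$ be the supremum of $|e(s,x)|/V[s,x]$ over its part $x\le r$. Then \eqref{K} gives
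\[
y(r)\lesssim1+y(r)^3\iint_{\sT_0}\frac{V[s,x]^2}{x^2}.
\]
By \eqref{Hminus} the integral is small when $T$ is small. So $y\lesssim1$ by continuity.

Together with \eqref{W}, \eqref{reg} and Step~1, this shows that
\begin{equation}\label{small}
\sup_{r\le t/2}|u-Q_\mu|\to0,\qquad\iint_{2d\le r\le t/2}\frac{w^2}{r^2}+\iint_{2d\le r\le4d}|\nabla w|^2<\infty.
\end{equation}
For the last integral we used $|\nabla W|\lesssim\int_{-1}^1|\zeta''(t+rx)|(1-x^2)^{-1/2}dx$.

\smallskip
{\bf Step 3:} {\em The energy.} Apply \eqref{Mor} with
\[
\alpha=\Big(1-\chi\Big(\frac r{2d}\Big)\Big)\Big(1-\frac{2r}t\Big)_+\Big(1-\chi\Big(\frac{t-r}\tau\Big)\Big)\chi\Big(\frac{4(t+r)}T\Big).
\]
We have $|\nabla\alpha|\lesssim1/r$. So the terms with $B$ and $U$, and those where the first factor is differentiated, are bounded by \eqref{small} uniformly in $\tau$. Each of the other factors $f$ satisfies $|f_t|\le-f_r$, so their contributions all have the same sign. For the second factor, $-f_r-|f_t|\ge1/t$ on $r<t/2$. Letting $\tau\to0$ we find
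\[
\int_0\frac{dt}t\int_{4d}^{t/2}E(t,r)\,dr<\infty.
\]
In particular, $\int_0E(t,\theta t)\,dt<\infty$ for some $\theta\in(\frac14,\frac12)$. By Lemma~\ref{lem:cone}~b), the energy in $\theta t<r<t$ is finite and tends to zero. With \eqref{small}, it follows that $\eps=u-Q_\mu$ tends to zero uniformly on $r<t$.

For $r\le4d$ we have $|p|+|q|\lesssim\mu d^{-1}D^{-1/2}+VL$, so
\[
\int_0^{4d}(p^2+q^2)r\,dr\lesssim(\mu L/d)^2\to0.
\]
Hence $\int_0^t(p^2+q^2)r\,dr\to0$ along a sequence of times, and by monotonicity as $t\to0$. Finally, $q=\eps_r-r^{-1}\eps\cos Q_\mu+O(\eps^2/r)$, and an integration by parts gives
\[
\int_0^t\Big(\eps_r-\frac{\cos Q_\mu}r\eps\Big)^2r\,dr=\int_0^t\Big(\eps_r^2+\frac{\eps^2}{r^2}\Big)r\,dr+O\big(\sup_{r<t}\eps^2\big).
\]
This proves \eqref{bubble}.
\end{proof}

\section{The modulation equation}\label{sec:mod}

In Sections~\ref{sec:mod}--\ref{sec:final}, $u$ is an arbitrary finite energy solution which satisfies \eqref{bubble}. Fix a nonzero $\cZ\in C_0^\infty(2,3)$ with $\cZ\ge0$. For small $t$ the equation
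\begin{equation}\label{orth}
\int\big(u(t,\ell x)-Q(x)\big)\cZ(x)\,dx=0
\end{equation}
has a unique solution $\ell=\ell(t)$ with $\frac12\le\lambda\ell\le2$. It is $C^1$ by the implicit function theorem, and $\lambda\ell\to1$. Our aim is the following result.

\begin{proposition}\label{prop:nec}
The scale $\ell$ is admissible.
\end{proposition}

Let $\delta>0$ be small and $g=u-Q_\ell$. We modify $u$ outside the cone as in Remark~\ref{rem:ext}. This does not change $\ell$ for small $t$, and it makes the energy in $r>t$ at most $\delta^2$. Thus we may assume that
\begin{equation}\label{delta}
\|g\|_H+\|p\|_{L^2(rdr)}+\|q\|_{L^2(rdr)}\lesssim\delta,\qquad|\ell'|\lesssim\Big|\int p\,\cZ(r/\ell)\,dr\Big|\lesssim\delta.
\end{equation}
The bound for $\ell'$ comes from differentiating \eqref{orth}. Implicit constants do not depend on $\delta$. Set
\[
D=\ell^2+r^2,\quad\rho=\frac{r^2}D,\quad\sigma=\frac rD,\quad k=\frac{2\ell}D,\quad Ag=g_r-\frac{\cos Q_\ell}rg=\sigma\Big(\frac g\sigma\Big)_r.
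\]
Our main unknown is
\[
Y(t,r)=\int_0^r\rho\,u_t\,dx.
\]
We have $\partial_tQ_\ell=-2\sigma\ell'$, $\rho_t=-k\ell'\rho$, and
\[
\rho\big(g_{rr}+r^{-1}g_r-r^{-2}g\cos2Q_\ell\big)=(\rho Ag)_r.
\]
Expanding the nonlinearity around $Q_\ell$, we rewrite \eqref{WM} as
\begin{equation}\label{Y}
Y_r=\rho(g_t-2\sigma\ell'),\qquad Y_t+k\ell'Y=\rho Ag+\int_0^r(N_2+N_3)\,dx,
\end{equation}
where
\[
N_2=k_r\ell'Y+\frac{\sin2Q_\ell}Dg^2=k_r\ell'Y+\ell(\sigma^4)_r\Big(\frac g\sigma\Big)^2,\qquad|N_3|\lesssim\frac{|g|^3}D.
\]
We measure the solution near the soliton by
\[
\Pi(t)=\int_0^\infty\frac{\ell Y^2}{r^3}\,dr,\qquad G(t)=\int_0^\infty\frac{\ell rg^2}{D^2}\,dr,\qquad\Gamma(t)=\frac1{\ell^2}\int_0^\ell|g|^3\,dr.
\]
Substitute $p=Y_r/\rho$ in \eqref{delta} and integrate by parts. With the Hardy and Cauchy--Schwarz inequalities this gives
\begin{equation}\label{basic}
m\lesssim\Pi\le\int_0^\infty\frac{\ell r^3p^2}{D^2}\,dr,\qquad\int_0^\infty|N_2|\,dr\lesssim\Pi+G\lesssim\frac{\delta^2}\ell.
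\end{equation}

The next lemma shows that the quadratic force is positive modulo a time derivative, and that it controls $G$.

\begin{lemma}\label{lem:pos}
There are $C^1$ functions $\Psi_1,\Psi_2$ with $|\Psi_j|\lesssim\delta\sqrt{\ell\Pi}$ such that
\begin{align}
\int_0^\infty N_2\,dr&=2\Pi-\Psi_1'+O(\delta(\Pi+G+\Gamma)),\label{pos}\\
G&\le\Psi_2'+C(\Pi+\Gamma).\label{equi}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Y}, $Y$ is $C^1$ in time with values in $L^2(r^{-3}dr)$. The multipliers $\Theta$ below are $C^1$ with values in the dual space $L^2(r^3dr)$. If $|\Theta|\lesssim\delta\ell/D$, then \eqref{Y} and \eqref{basic} give
\begin{equation}\label{Theta}
\int\Theta\,(Y_t-\rho Ag)\,dr=O(\delta(\Pi+G+\Gamma)).
\end{equation}
For $N_3$ we used $\int_r^\infty|\Theta|\lesssim\delta\ell D^{-1/2}$ and $\int\ell D^{-3/2}|g|^3\lesssim\Gamma+\delta G$.

First take $\Theta=kg$ and $\Psi_1=\int kgY$. Integrating by parts and using \eqref{Theta},
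\begin{align*}
\int N_2&=\ell'\int k_rY-\int kg\,\rho Ag\\
&=\ell'\int k_rY-\Psi_1'+\int k_tgY+\int kg_tY+O(\delta(\Pi+G+\Gamma)).
\end{align*}
We have $\int|gY|/D\lesssim\delta\sqrt{\Pi/\ell}$ and $|k_t|\lesssim|\ell'|/D$. This gives the bound for $\Psi_1$, and $\int k_tgY=O(\delta\Pi)$. Since $k/\rho=2\ell/r^2$ and $k_r=-2k\sigma$,
\[
\int kg_tY=\int\frac\ell{r^2}(Y^2)_r+2\ell'\int k\sigma Y=2\Pi-\ell'\int k_rY.
\]
This proves \eqref{pos}.

For a function $f$ let $f^\perp=f-c\sigma$, with $c$ chosen so that $\int r^2D^{-3}f^\perp dr=0$. Define
\[
\cS_\ell f=-\frac1{\rho\sigma}\int_0^r\frac{\ell x^2}{D^3}f^\perp\,dx=\frac1{\rho\sigma}\int_r^\infty\frac{\ell x^2}{D^3}f^\perp\,dx,
\]
and take $\Theta=\cS_\ell g$. Then
\[
\int\Theta\rho Ag=\int\frac{\ell r(g^\perp)^2}{D^2}\gtrsim G,
\]
because \eqref{orth} bounds $c$ in terms of $g^\perp$.

By scaling, it suffices to estimate $\Theta$ at a time when $\ell=1$. Use the first formula for $r\le1$ and the second for $r\ge1$. With respect to $dx/x$, the kernel of $f^\perp\mapsto D\,\cS_\ell f$ and its $\ell$ derivative are then $O(\min(x/r,r/x)^3)$. Hence
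\[
|\cS_1f|\lesssim\frac{\|f\|_\infty}D,\qquad\|\cS_1f\|_{L^2(r^3dr)}+\|(\partial_\ell\cS_\ell)f\|_{L^2(r^3dr)}\lesssim\|f\|_{L^2(dr/r)}.
\]
Moreover $\cS_1\sigma=0$, and an integration by parts gives
\[
\cS_1g_t=\cS_1(Y_r/\rho)=-r^{-3}Y+4\cS_1(Y/r).
\]
Therefore $\|\Theta\|_{L^2(r^3dr)}\lesssim\delta$ and $\|\Theta_t\|_{L^2(r^3dr)}\lesssim\sqrt\Pi$. By \eqref{Theta},
\[
\frac d{dt}\int\Theta Y\ge C^{-1}G-C(\Pi+\delta G+\delta\Gamma).
\]
So \eqref{equi} holds with $\Psi_2$ a constant multiple of $\int\Theta Y$.
\end{proof}

\section{The cubic terms}\label{sec:cubic}

To use the sign in \eqref{pos} we must show that $N_3$ is small compared to $\Pi$. In this section we assume that
\begin{equation}\label{hyp}
h\le t/10,\qquad\ell(t)\le\sqrt\delta\,h,
\end{equation}
and we abbreviate $b=b(t,5h)$. By \eqref{delta}, $b\lesssim\sqrt\delta$. We shall use the radial Strichartz estimate
\begin{equation}\label{Str}
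\|e^{it|\nabla|}f\|_{L^3(\R^{4+1})}\lesssim\|f\|_{\dot H^{1/3}(\R^4)},\qquad f\text{ radial},
\end{equation}
which is a case of \cite[Theorem 1.3]{Ste}.

\begin{lemma}\label{lem:core}
We have $G[t,3h]+\delta^{-1}\Gamma[t,3h]\lesssim\Pi[t,5h]+b$.
\end{lemma}

\begin{proof}
We first show that for every small $s$,
\begin{equation}\label{core}
\Gamma[s,\ell(s)]\lesssim\delta M^2,\qquad M^2:=(\Pi+G)[s,2\ell(s)]\lesssim\delta^2.
\end{equation}
Translate and rescale so that $s=0$ and $\ell(0)=1$. On $|t|\le2$ we have $|\ell-1|\lesssim M$. The radial function $\psi=(u-Q)/r$ on $\R^{4+1}$ thus satisfies $|r\psi-g|\lesssim Mr$ and $\|\psi\|_{L^2(|t|\le2,\,r\le4)}\lesssim M$. Its energy norm is $O(\delta)$, and by \eqref{nlip}
\[
(\partial_t^2-\Delta)\psi=F,\qquad|F|\lesssim(1+r^2)^{-2}|\psi|+|\psi|^3.
\]
The standard Strichartz estimates and a continuity argument give $\|\psi\|_{L^3L^6\cap L^2L^8}\lesssim\delta$ on $|t|\le2$.

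Let $\vartheta=\chi(|t|)\chi(r/2)$. Then $(\partial_t^2-\Delta)(\vartheta\psi)=\partial_tF_0+F_1$, with
\[
F_0=2\vartheta_t\psi,\qquad F_1=\vartheta F-2\,\mathrm{div}(\psi\nabla\vartheta)-(\vartheta_{tt}-\Delta\vartheta)\psi.
\]
Put $M_j=\|F_0\|_{L^1\dot H^j}+\|F_1\|_{L^1\dot H^{j-1}}$, so that $M_1\lesssim\delta$. Since $L^{4/3}\subset\dot H^{-1}$,
\[
\|\vartheta\psi\|_{L^\infty L^2}\lesssim M_0\lesssim M+\|\psi\|_{L^2L^8}^2\|\vartheta\psi\|_{L^\infty L^2}.
\]
Hence $M_0\lesssim M$. By \eqref{Str}, Duhamel's formula and interpolation,
\[
\|\vartheta\psi\|_{L^3}^3\lesssim M_{1/3}^3\lesssim M_0^2M_1\lesssim\delta M^2.
\]
This gives \eqref{core}.

Now let $\phi(s)=\chi(|s-t|/h-2)$. Cover its support by intervals $I(s_j,\ell(s_j))$ whose doubles have bounded overlap. On each double, $\sup\phi^2\lesssim\inf\phi^2+\ell^2/h^2$. So \eqref{core} and \eqref{basic} yield
\[
\int\phi^2\Gamma\lesssim\delta\int\phi^2(\Pi+G)+\delta b.
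\]
On the other hand, \eqref{equi} and $h^{-1}\sqrt{\ell\Pi}\le\Pi+\ell/h^2$ yield
\[
\int\phi^2G\lesssim\Pi[t,5h]+b+\int\phi^2\Gamma.
\]
The two bounds together prove the lemma.
\end{proof}

\begin{lemma}\label{lem:far}
If also $\Pi[t,5h]\le1$, then
\[
X:=\iint_{\sT(t,3h)}\frac{|g|^3}D\lesssim\sqrt\delta\,\big(\Pi[t,5h]+b\big).
\]
\end{lemma}

\begin{proof}
Write $\sT=\sT(t,3h)$, $N=N_2+N_3$, $X_0=\Pi[t,5h]+b$ and $R=\delta^{-1/2}$. By Lemma~\ref{lem:core}, $\|N\|_{L^1(\sT)}\lesssim X_0+X$. The region $r\le R\ell$ contributes $O((\Gamma+\delta RG)[t,3h])=O(\sqrt\delta X_0)$ to $X$.

\smallskip
{\bf Step 1:} {\em Decomposition of $g$.} By \eqref{Y}, the function $f=\rho g$ satisfies
\[
Y_r-f_t=F_1,\qquad f_r+\frac fr-Y_t=F_2-\int_0^rN\,dx,
\]
where $F_1=-\rho_tg-2\rho\sigma\ell'$ and $F_2=k\ell'Y+2\rho_rg$. One checks that $\int(F_1^2+F_2^2)\,dr\lesssim\Pi+G$. We claim that
\begin{equation}\label{split}
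\iint_\sT\frac{(f+\cK N)^2}{r^2}\lesssim\iint_\sT(F_1^2+F_2^2)\lesssim X_0.
\end{equation}
Suppose first that $N=0$. Then
\[
\tfrac12\partial_r(Y^2+f^2)-\partial_t(Yf)\le YF_1+fF_2,
\]
and $Y,f$ vanish at $r=0$. So the $L^2$ norm of $(Y,f)$ on the slice of $\sT$ at height $r$ is at most $\int_0^r\|(F_1,F_2)(x)\|_{L^2}dx$. Hardy's inequality gives \eqref{split}.

In general, approximate $N$ uniformly by smooth functions $\tilde N$ which vanish near $r=0$. The pair $\tilde f=-\cK\tilde N$, $\tilde Y=\int_0^r\tilde f_t$ solves the system with $F_1=F_2=0$ and with $\tilde N$ in place of $N$. Subtract it, include $\int_0^r(\tilde N-N)$ in $F_2$, and pass to the limit using \eqref{K}.

\smallskip
{\bf Step 2:} {\em For every $s\in I(t,3h)$,}
\begin{equation}\label{vert}
\iint_{\{(t',r)\in\sT:\ r\ge|t'-s|,\ r\ge R\ell(t')\}}\frac{g^2}{r^2}\lesssim\sqrt\delta.
\end{equation}
Let $r_0=R\ell(s)$. Since $|\ell'|\lesssim\delta$, we have $r\ge r_0/2$ on the domain. The strip $r\le r_0+|t'-s|$ has width at most $2r_0$ in time, so it contributes $O(\delta^2)$.

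In the region $r\ge r_0+|t'-s|$ we use $g^2\lesssim w^2+\ell^2/r^2$. There $|w|\lesssim\sqrt\delta$. The energy on time slices of this region, and the flux through its null boundary, are bounded by the energy of $u(s)$ in $r\ge r_0$, which is $O(\delta)$. Let $\alpha$ in \eqref{Mor} tend to the indicator function of the region. This gives $\iint w^2/r^2\lesssim\delta$. Finally $\ell/r\le R^{-1}$ on the domain, so Hardy's inequality for $\sqrt\ell$ gives
\[
\iint\frac{\ell^2}{r^4}\lesssim\frac1R\int_{I(t,3h)}\frac{\ell(t')\,dt'}{(r_0+|t'-s|)^2}\lesssim\frac1R\Big(\frac1R+m[t,3h]\Big)\lesssim\sqrt\delta.
\]

\smallskip
{\bf Step 3:} {\em Conclusion.} For $r\ge R\ell$ we have $f\asymp g$, and hence
\[
|g|^3\lesssim\delta\,(f+\cK N)^2+|\cK N|\,g^2.
\]
For the first term use \eqref{split}. For the second use \eqref{K}, Fubini's theorem and \eqref{vert}. We obtain $X\lesssim\sqrt\delta(X_0+X)$. Since $X$ is finite, the lemma follows.
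\end{proof}

We can now state the almost concavity of $\ell\log(h/\ell)$. Let
\begin{align*}
\gamma(t,h)&=\frac1h\sup_{I(t,h)}\Big|\int\chi(r/h)\rho g\,dr\Big|+\frac1{h^2}\int_{I(t,h)}\int_h^{2h}|g|\,dr\,ds,\\
\cR(t,h)&=\gamma(t,h)+b(t,5h)+\sqrt\delta\,\Pi[t,5h].
\end{align*}

\begin{proposition}\label{prop:conc}
For all small $t$,
\begin{equation}\label{crude}
\Pi[t,t/4]\le1.
\end{equation}
If $\delta^{-1/2}\ell(t)\le h\le t/20$, then there is a function $\Phi$ on $I(t,h)$ with
\begin{equation}\label{conc}
\Phi''=-\Pi,\qquad0\le\Phi-\ell\log\frac h\ell\lesssim h\,\cR(t,h).
\end{equation}
In particular, $\Phi$ is positive and concave, so that
\begin{equation}\label{mass}
\Pi[t,h/2]\lesssim\frac{\Phi(t)}h\lesssim\frac{\ell(t)}h\log\frac h{\ell(t)}+\cR(t,h).
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{conc}, and hence \eqref{mass}, assuming \eqref{hyp} and $\Pi[t,5h]\le1$. Write $\chi=\chi(r/h)$ and $\chi_h=-\partial_r\chi$. Define $z$ by $z(0)=0$ and $z'(\ell)=\int\chi\rho\sigma\,dr=\log(h/\ell)+O(1)$. On $I(t,h)$,
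\[
Z:=z(\ell)-\frac12\int\chi\rho g\,dr=\ell\log\frac h\ell+O(h\cR).
\]
The two equations in \eqref{Y} give
\begin{align*}
\int\chi_hY&=-2Z'-\int\chi\rho_tg,\\
\frac d{dt}\int\chi_hY&=\int\chi_h(\rho Ag-k\ell'Y)+\int\chi(N_2+N_3).
\end{align*}
Here $\int|\rho_tg|\lesssim\delta\sqrt{\ell\Pi}$, and $|\int\chi_h\rho Ag|\lesssim h^{-2}\int_h^{2h}|g|$ after an integration by parts. By Cauchy--Schwarz,
\[
\int\chi_h|k\ell'Y|+\int_h^\infty|N_2|\lesssim\frac\ell h\Pi+\frac{\ell}{h^2}.
\]
Combining this with \eqref{pos} and Lemmas~\ref{lem:core} and~\ref{lem:far}, we find
\[
Z''+\Pi=R_1'+R_2,\qquad h^{-1}\|R_1\|_{L^1(I(t,h))}+\|R_2\|_{L^1(I(t,h))}\lesssim\cR(t,h).
\]
Integrating twice and adding a multiple of $h\cR$ gives \eqref{conc}.

It remains to prove \eqref{crude}. For any $h\le t/10$ we have
\[
\Pi[t,5h]\le1\quad\Longrightarrow\quad\Pi[t,h/2]\lesssim\delta^{1/4}.
\]
Indeed, if $\ell(t)\le\sqrt\delta h$ this follows from \eqref{mass} and $\gamma\lesssim\delta$. Otherwise it follows from \eqref{basic}. Suppose that $\Pi[t_0,h_0]>1$ with $h_0=t_0/4$. Divide $I(t_0,h_0)$ into twenty equal intervals and apply the implication with $h=h_0/10$. For one of the centers $t_1$ we must have $\Pi[t_1,h_0/2]>1$. Iterating, we obtain intervals of mass greater than one which shrink to a point of $I(t_0,t_0/2)$. This is impossible, since $\Pi$ is locally bounded.
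\end{proof}

\section{Estimates near the soliton}\label{sec:inner}

Here we control the solution in $r\le h$ by the flux at $r\asymp h$, which we measure by
\[
a(t,h)^2=\int_{I(t,6h)}\int_h^{2h}\Big(w_t^2+w_r^2+\frac{w^2}{r^2}\Big)dr\,ds.
\]

\begin{lemma}\label{lem:in}
Let $h\le t/10$, $a=a(t,h)$, and $\ell\le h/100$ on $I(t,6h)$.

a) For every $r\le h$ we have $\int_{I(t,4h)}1_{r\ge3\ell(s)}\,g(s,r)^2\,ds\lesssim ha^2$.

b) Suppose also that $\ell$ varies by at most a factor $2$ on $I(t,6h)$. Put $b_0=\ell(t)/h$ and $L=|\log b_0|$. Then
\[
\Pi[t,h]\lesssim\frac{a^2}{b_0L}+b_0,\qquad\sup_{I(t,h)}\int_0^h|g|\,dr\lesssim h(a+b_0).
\]
\end{lemma}

\begin{proof}
a) Let $\omega=r^2$ for $r\ge2\ell$, and $\omega=\frac14r^4\ell^{-2}e^{r/\ell-2}$ for $r\le2\ell$. By \eqref{pq},
\begin{multline*}
\tfrac12\partial_r\big(\omega(p^2+q^2)\big)-\partial_t(\omega pq)\\
=\Big(\frac{\omega_r}2+\frac{\omega\cos u}r\Big)p^2+\Big(\frac{\omega_r}2-\frac{\omega(1+\cos u)}r\Big)q^2-\omega_tpq.
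\end{multline*}
For $r<2\ell$ we have $\omega_r=(4/r+1/\ell)\omega$ and $|\omega_t|\lesssim\delta\omega/\ell$, so the right side is at least $\omega p^2/r$. For $r>2\ell$ we have $\cos u\le-\frac12$, so it is at least $rq^2/2$. Hence, for $h_1\le4h$, the function
\[
\cM_{h_1}(r)=\int_{I(t,h_1+r)}\omega\,(p^2+q^2)(s,r)\,ds
\]
is nondecreasing on $(0,2h]$. Moreover, for $r\le h$,
\begin{equation}\label{mono}
\int_{I(t,h_1)}\int_0^r\Big(1_{x<2\ell}\frac{\omega p^2}x+1_{x>2\ell}\,xq^2\Big)dx\,ds\lesssim\cM_{h_1}(r)\lesssim ha^2.
\end{equation}
By \eqref{orth}, $g(s,\cdot)$ vanishes at some point of $(2\ell,3\ell)$. At that point $\Lambda=r\cot(u/2)$ equals $\ell$. Since $\Lambda_r=-rq/(1-\cos u)$, we get for $r\ge3\ell$
\[
|g|\le\frac{2|\Lambda-\ell|}r\lesssim\frac1r\int_{2\ell}^rx|q|\,dx\lesssim\Big(\int_{2\ell}^rq^2x\,dx\Big)^{1/2}.
\]
Now a) follows from \eqref{mono}.

b) We use the virial identity in the form
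\[
rp^2=-\partial_t(r^2pq)+\partial_t^2\big(r(1+\cos u)\big)+\tfrac12\partial_r\big(r^2p^2+r^2q^2+2rq\sin u\big).
\]
Test it with $\chi(|s-t|/2h)^2\chi(2r/h)$. The first term on the right is bounded by half of the left side plus $Ch^{-2}\iint r^3q^2$. The latter is $O(h(a^2+b_0^2))$, by \eqref{mono} for $r>2\ell$ and by \eqref{delta} for $r<2\ell$. For the other two terms we use a), \eqref{mono}, and
\[
\sin^2u\lesssim1+\cos u\lesssim\ell^2/D+1_{r\ge3\ell}\,g^2.
\]
The result is $\int_{I(t,2h)}\int_0^{h/2}rp^2\lesssim h(a^2+b_0^2L)$. With $\ell_0=\ell(t)$ and \eqref{mono}, this gives
\[
\int_{4\ell_0}^{h/2}\cM_h(r)\,\frac{dr}r\lesssim h(a^2+b_0^2L).
\]
Now integrate the upper bound for $\Pi$ in \eqref{basic} over $I(t,h)$. The region $r\le4\ell_0$ contributes $O(\cM_h(4\ell_0)/\ell_0)$ by \eqref{mono}, and the region $r\ge h/2$ contributes $O(b_0)$. So
\[
\Pi[t,h]\lesssim b_0+\int_{4\ell_0}^{h/2}\frac{\ell_0}{r^2}\,\cM_h(r)\,\frac{dr}r\lesssim b_0+\frac1{\ell_0L}\int_{4\ell_0}^{h/2}\cM_h(r)\,\frac{dr}r.
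\]
The last step is Chebyshev's integral inequality, since $\cM_h$ increases and $r^{-2}$ decreases. This proves the first bound.

It implies $\int_{I(t,h)}\ell'^2\lesssim h(a+b_0)^2$. For $6\ell_0\le r\le h$, part a) and \eqref{mono} then give
\[
\|g(\cdot,r)\|_{L^2(I(t,h))}+r\|g_t(\cdot,r)\|_{L^2(I(t,h))}\lesssim\sqrt h\,(a+b_0).
\]
Hence $|g|\lesssim(a+b_0)\sqrt{h/r}$ there, and the second bound follows.
\end{proof}

Take $h=r=t/10$ in a). Since $\ell/r\lesssim|g|+|w|$, we obtain $\int_{I(t,h)}\ell^2h^{-3}\,ds\lesssim a(t,h)^2$. Lemma~\ref{lem:cone}~a) shows that $\int_0a(t,t/10)^2\,dt/t<\infty$. Therefore
\begin{equation}\label{dini}
\int_0\frac{\ell^2}{t^3}\,dt<\infty.
\end{equation}

\section{The final estimate}\label{sec:final}

We now prove Proposition~\ref{prop:nec}. Fix $\kappa$, write $d=d_\kappa$, and take $\delta$ small depending on $\kappa$. If $h_\kappa(t)<\kappa^2t$, then $\kappa\ell\lesssim\delta h_\kappa$ by \eqref{delta}. Otherwise $d=\kappa^3t$. In both cases $\ell\le\sqrt\delta\,d$ for small $t$. So Proposition~\ref{prop:conc} applies for $d(t)\le h\le t/20$, and Lemma~\ref{lem:in}~b) applies for $d(t)\le h\le2d(t)$. We take $T$ so small that all this holds on $(0,4T]$. Define
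\[
\fe=1_{r\ge d/4}\Big(\frac{w^2}{r^2}+\frac{\ell^2}{r^4}+1_{r\le5d}\,(w_t^2+w_r^2)\Big),\qquad X(J)=\int_J\int_0^\infty\fe\,dr\,dt.
\]
This is finite for compact intervals $J\subset(0,4T]$.

\medskip
{\bf Step 1:} {\em For such intervals,}
\begin{equation}\label{X}
X(J)\lesssim1+\int_J\frac{\ell^2}{d^3}\,dt.
\end{equation}
Let $\theta$ be a small absolute constant. Apply \eqref{Mor} on $J$ with $\alpha=\alpha_0(r/d)$. Here $\alpha_0$ is continuous, vanishes on $[0,\theta]$, is affine on $[\theta,2\theta]$, and equals $\min(x,5)^{3/2}$ for $x\ge2\theta$. On the support of $\alpha$ the function $w$ is small, and the right side of \eqref{Mor} is $O(1)$. We have $|\alpha_t|\le5\kappa\alpha_r$. For $r\ge2\theta d$ we also have $r\alpha_r\le\frac32\alpha$, whence $\alpha B-\alpha_rU\ge\frac14\alpha w^2/r^2$. It follows that
\[
X(J)\lesssim1+C_\theta\int_J\frac{\ell^2}{d^3}+\theta^{3/2}\int_J\int_{\theta d}^{2\theta d}\frac{g^2}{r^2}.
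\]
Cover $J$ by intervals $I(t_j,d(t_j))$ with $t_j\in J$ whose sixfold dilates have bounded overlap. By Lemma~\ref{lem:in}~a), the last term is at most
\[
C\theta^{1/2}\sum_ja(t_j,d(t_j))^2\lesssim\theta^{1/2}\big(X(J)+1\big).
\]
The constant accounts for the two time intervals of length $O(d)$ adjacent to $J$, where we use the energy bound. For small $\theta$ we obtain \eqref{X}.

Since $\ell^2/d^3\le V_\kappa$, Lemma~\ref{lem:V}~a), \eqref{basic} and \eqref{crude} now give
\begin{equation}\label{block}
X([t,2t])\lesssim_\kappa1.
\end{equation}

\medskip
{\bf Step 2:} {\em For $d(t)\le h\le t/20$ we have $\cR(t,h)\lesssim\cR_*(t,h)$, where}
\[
\cR_*(t,h)=c(t,h)+\sqrt\delta\,\Pi[t,5h],\qquad c(t,h)^2=\int_{I(t,15h)}\int_0^{15h}\frac rh\,\fe\,dr\,ds.
\]
Write $c=c(t,h)$. For $s\in I(t,5h)$, the box $I(s,d(s))\times[d(s),2d(s)]$ shows that $\ell(s)\lesssim c\sqrt{h\,d(s)}$. In particular $b(t,5h)\lesssim c$. The second term of $\gamma$ is $O(c)$ by Cauchy--Schwarz.

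For the first term of $\gamma$, fix $s\in I(t,h)$. Choose $x_0=2^{-j}h\in[d(s)/2,d(s))$ with $j\ge0$. Lemma~\ref{lem:in}~b) at $(s,2x_0)$ gives
\[
\int_0^{2x_0}|g(s,r)|\,dr\lesssim c\sqrt{hx_0}.
\]
For $r\ge x_0$ we have $\rho g=w+O(\ell/r)$, and $\int_{x_0}^{2h}\ell(s)r^{-1}dr\lesssim ch$. It remains to bound, for dyadic $x\in[x_0,h/2]$, the value at $s$ of
\[
f_x(s')=\int\big(\chi(r/2x)-\chi(r/x)\big)\,w(s',r)\,dr.
\]
By \eqref{WM} and integration by parts, $|f_x|+x^2|f_x''|\lesssim\int_x^{4x}|w|\,dr$. Hence
\[
|f_x(s)|\lesssim\frac1x\int_{I(s,x)}\int_x^{4x}|w|\lesssim c\sqrt{hx}.
\]
Summing over $x$ gives $\gamma\lesssim c$.

\medskip
{\bf Step 3:} {\em Let $M=10\kappa^{-2}$ and $d(t)\le h\le2\kappa^3t$. Then}
\begin{equation}\label{H1}
\Pi[t,h]\lesssim_\kappa\cR_*(t,Mh).
\end{equation}
{\em If moreover $h_\kappa(t)<\kappa^2t$ and $h\le2d(t)$, then}
\begin{equation}\label{H2}
|\log\delta|\,\frac{\ell(t)}{d(t)}\lesssim_\kappa\cR_*(t,Mh).
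\end{equation}
Note that $5Mh\le t/20$, and that $\cR_*(t,h')\lesssim_\kappa\cR_*(t,Mh)$ for $h\le h'\le Mh$.

{\bf Case 1:} $h_\kappa(t)<\kappa^2t$. Let $h_1=\max(h,h_\kappa(t))$ and $h_2=10h_1/\kappa\le Mh$. Let $Z=\ell\log(h_2/\ell)$, and let $\Phi$ be given by \eqref{conc} on $I(t,h_2)$. We take maxima and minima over $I(t,h_1)$. There $\log\ell$ oscillates by at least $\kappa$, so $\min Z\le e^{-\kappa/2}\max Z$. On the other hand, $\Phi$ is positive and concave on $I(t,h_2)$, so
\[
\max\Phi\le\frac{h_2+h_1}{h_2-h_1}\min\Phi\le e^{\kappa/4}\min\Phi.
\]
By \eqref{conc},
\[
\max Z\le e^{-\kappa/4}\max Z+Ch_2\cR(t,h_2).
\]
Thus $Z(t)\lesssim_\kappa h_2\cR(t,h_2)$. This gives \eqref{H2}, because $h_2/\ell(t)\ge\delta^{-1/2}$. With \eqref{mass} it gives \eqref{H1}.

{\bf Case 2:} $h_\kappa(t)=\kappa^2t$. Now $d(t)\le h\le2d(t)$. In the notation of Lemma~\ref{lem:in}~b), that lemma and \eqref{mass} give
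\[
\Pi[t,h]\lesssim\min\Big(\frac{a^2}{b_0L},\,b_0L\Big)+b_0+\cR(t,2h)\le a+b_0+\cR(t,2h).
\]
Since $a+b_0\lesssim c(t,h)$, we again obtain \eqref{H1}.

\medskip
{\bf Step 4:} {\em Summation.} For $0<\tau<T$ consider the finite quantities
\[
X_\tau=X([\tau,T]),\qquad S_\tau=\int_\tau^T\int_{d(t)}^{t/20}\Pi[t,h]^2\,\frac{dh\,dt}{h^2}.
\]
By Fubini's theorem and \eqref{block},
\begin{equation}\label{csum}
\int_\tau^T\int_{d}^{t/20}c(t,h)^2\,\frac{dh\,dt}{h^2}\lesssim X([\tau/4,2T])\lesssim_\kappa1+X_\tau.
\end{equation}
Consequently,
\begin{equation}\label{Rsum}
\int_\tau^T\int_d^{2\kappa^3t}\cR_*(t,Mh)^2\,\frac{dh\,dt}{h^2}\lesssim_\kappa1+X_\tau+\delta S_\tau.
\end{equation}
By \eqref{H1}, this bounds the part $h\le2\kappa^3t$ of $S_\tau$. The remaining part is reduced to it by
\[
\Pi[t,t/20]^2\lesssim_\kappa\int_{t/2}^{2t}\int_{\kappa^3s}^{2\kappa^3s}\Pi[s,h]^2\,\frac{dh\,ds}{h^2},
\]
where we use \eqref{crude} for $s\notin[\tau,T]$. So $S_\tau\lesssim_\kappa1+X_\tau+\delta S_\tau$, and therefore $S_\tau\lesssim_\kappa1+X_\tau$.

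We now return to \eqref{X}. Where $h_\kappa=\kappa^2t$ we have $d=\kappa^3t$. Elsewhere we square \eqref{H2}, integrate it against $h^{-2}dh$ over $[d,2d]$, and use \eqref{Rsum}. The result is
\[
X_\tau\lesssim_\kappa1+\int_0^T\frac{\ell^2}{t^3}\,dt+\frac{1+X_\tau}{|\log\delta|^2}.
\]
For small $\delta$ the last term can be absorbed. By \eqref{dini}, $X_\tau$ and $S_\tau$ stay bounded as $\tau\to0$.

Finally, \eqref{basic}, \eqref{conc} and Step~2 show that on $\Omega_\kappa$,
\[
m[t,h]+\beta(t,h)\lesssim\Pi[t,5h]+c(t,h).
\]
The right side is square integrable against $h^{-2}$, by the bound for $S_\tau$ and \eqref{csum}. Near $t=0$ the function $\ell$ does not depend on $\delta$, and $\kappa$ was arbitrary. This proves Proposition~\ref{prop:nec}.\qed

\section{Proof of the main theorem}

Let $\lambda$ be a blow-up rate. By Proposition~\ref{prop:nec} there is an admissible scale $\ell$ with $\lambda\ell\to1$. Proposition~\ref{prop:reg} then provides a function $\mu$ which satisfies \eqref{cond} and $\lambda\mu\to1$.

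Conversely, suppose that $1/\lambda$ is asymptotic to a function which satisfies \eqref{cond}. That function is an admissible scale by Lemma~\ref{lem:V}~c). Let $\mu$ be its regularization from Proposition~\ref{prop:reg}. Proposition~\ref{prop:exist} gives a smooth solution in the cone which satisfies \eqref{bubble} with the rate $1/\mu$. Since $\|Q_\mu-Q_{1/\lambda}\|_H\to0$, it also satisfies \eqref{bubble} with the rate $\lambda$. Remark~\ref{rem:ext} extends it to a degree one solution with energy arbitrarily close to $\cE(Q)$. Theorem~\ref{Main} is proved.\qed

\begin{proof}[Proof of Corollary~\ref{Cor}]
The argument above also shows that $\lambda$ is a blow-up rate exactly when $1/\lambda$ is asymptotic to an admissible scale.

a) Mollifying on dyadic intervals, we find a scale $\ell$ with $\lambda\ell\to1$ and $\sqrt\ell\in W^{1,2+\alpha}$. Then $m\in L^{1+\alpha/2}\subset H^{-1/2}$. By Lemma~\ref{lem:V}~a) and Hardy's inequality, $V_\kappa\in L^1$. So $b$ and $\ell/d_\kappa$ are small on $\Omega_\kappa$, and there
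\[
\beta^2\lesssim b^2\log^2b\lesssim b^{3/2}\lesssim h^{-3/2}\int_{I(t,h)}\frac{\ell^{3/2}}{d_\kappa}\,ds.
\]
Since $h\ge d_\kappa(s)/2$ for $s\in I(t,h)$, Fubini's theorem gives
\[
\iint_{\Omega_\kappa}\frac{\beta^2}{h^2}\lesssim\int_0(\ell/d_\kappa)^{1/2}\,V_\kappa<\infty.
\]
Thus $\ell$ is admissible. The examples follow, since $t^{(1+\nu)/2}$ and all Lipschitz functions lie in $W^{1,2+\alpha}$ for small $\alpha$.

b) This is \eqref{dini}.

c) Let $s=|\log t|$ and $f(s)=s^{-1/2}(\log s)^{-\alpha}$. In both cases $\mu=1/\lambda$ satisfies $\mu'\asymp\mu/t\asymp f$. We have $t\mu''=O(f/s)$ in the first case, and $t\mu''=O(f)$ in the second. By the trace theorem, $\int_0tF'^2dt<\infty$ implies $F\in H^{1/2}$. So \eqref{cond} holds if $\int^\infty f^2ds<\infty$, respectively if $\int^\infty f^2\log^2s\,ds<\infty$. These conditions mean $\alpha>\frac12$ and $\alpha>\frac32$.

The first is necessary by b). For the second, let $\ell$ be any scale with $\lambda\ell\to1$, and let $t/200<h<t/100$. For $t'\in I(t,h)$,
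\[
\ell(t')\log\frac h{\ell(t')}=\big(\tfrac12+o(1)\big)f(s)\log s\cdot t'(2+\sin\log t').
\]
The last factor is not affine on any interval, and it is homogeneous under dilation by $e^{2\pi}$. Hence $\beta(t,h)\gtrsim f(s)\log s$, and $\ell$ is not admissible when $\alpha\le\frac32$.

d) Let $t_j=2^{-j}$ and $h_j=2^{j/2}e^{-1/t_j}$. Take $\lambda=e^{1/t}f(t)$, where the smooth function $f$ takes values in $[1,2]$, drops from $2$ to $1$ on each $[t_j,t_j+h_j]$, and satisfies $f'\le C/t$. Then $\lambda$ is decreasing for small $t$. If $\lambda\mu\to1$, then Cauchy--Schwarz gives $\int_{t_j}^{t_j+h_j}\mu'^2/\mu\gtrsim2^{-j/2}$. So each large $j$ contributes at least $C^{-1}2^{-j}\log(t_j/h_j)\gtrsim1$ to $\iint_\Sigma(\mu'^2/\mu)[t,h]^2h^{-2}$. The second condition in \eqref{cond} therefore fails. The functions $e^{1/t}$ and $2e^{1/t}$ are blow-up rates by a).
\end{proof}

\begin{thebibliography}{DKMM}

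\bibitem[CTZ]{CTZ} Christodoulou, D., Tahvildar-Zadeh, A.~S., {\em On the regularity of spherically symmetric wave maps}, Comm. Pure Appl. Math. 46 (1993), 1041--1091.

\bibitem[Col]{Col} Colbrook, M.~J., {\em Harmonic spheres and singularities of critical wave maps}, arXiv:2612.25611.

\bibitem[Cop]{Cop} Copson, E.~T., {\em On the Riemann--Green function}, Arch. Rational Mech. Anal. 1 (1958), 324--348.

\bibitem[CKLS]{CKLS} C\^ote, R., Kenig, C., Lawrie, A., Schlag, W., {\em Characterization of large energy solutions of the equivariant wave map problem: I}, Amer. J. Math. 137 (2015), 139--207.

\bibitem[DHKS]{DHKS} Donninger, R., Huang, M., Krieger, J., Schlag, W., {\em Exotic blowup solutions for the $u^5$ focusing wave equation in $\R^3$}, Michigan Math. J. 63 (2014), 451--501.

\bibitem[DKMM]{DKMM} Duyckaerts, T., Kenig, C., Martel, Y., Merle, F., {\em Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022), 779--871.

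\bibitem[GK]{GK} Gao, C., Krieger, J., {\em Optimal polynomial blow up range for critical wave maps}, Commun. Pure Appl. Anal. 14 (2015), 1705--1741.

\bibitem[JK]{JK} Jendrej, J., Krieger, J., {\em Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.

\bibitem[JL]{JL} Jendrej, J., Lawrie, A., {\em Soliton resolution for energy-critical wave maps in the equivariant case}, arXiv:2106.10738.

\bibitem[JLR]{JLR} Jendrej, J., Lawrie, A., Rodriguez, C., {\em Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 1135--1198.

\bibitem[Jeo]{Jeo} Jeong, U., {\em Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem}, arXiv:2312.16452.

\bibitem[Kim]{Kim} Kim, K., {\em Sharp universal rate for stable blow-up of corotational wave maps}, arXiv:2202.11150.

\bibitem[KP]{KP} Krieger, J., Palacios, J.~M., {\em Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

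\bibitem[KST]{KST} Krieger, J., Schlag, W., Tataru, D., {\em Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.

\bibitem[Mor]{Mor} Morawetz, C.~S., {\em Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.

\bibitem[Pil]{Pil} Pillai, M., {\em Global, non-scattering solutions to the energy critical wave maps equation}, arXiv:2010.08086.

\bibitem[RR]{RR} Rapha\"el, P., Rodnianski, I., {\em Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012), 1--122.

\bibitem[RS]{RS} Rodnianski, I., Sterbenz, J., {\em On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010), 187--242.

\bibitem[Rod]{Rod} Rodriguez, C., {\em Threshold dynamics for corotational wave maps}, Anal. PDE 14 (2021), 2123--2161.

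\bibitem[SS]{SS} Shatah, J., Struwe, M., {\em Geometric wave equations}, Courant Lecture Notes in Mathematics 2, 1998.

\bibitem[STZ]{STZ} Shatah, J., Tahvildar-Zadeh, A.~S., {\em On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994), 719--754.

\bibitem[Ste]{Ste} Sterbenz, J., {\em Angular regularity and Strichartz estimates for the wave equation}, with an appendix by I.~Rodnianski, Int. Math. Res. Not. 2005, no.~4, 187--231; arXiv:math/0402192.

\bibitem[Str]{Str} Struwe, M., {\em Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003), 815--823.

\end{thebibliography}
\end{document}
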